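\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The lattice point problem in the Siegel upper half space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We count the elements of norm at most $T$ in an arbitrary lattice in $Sp_{2n}(\R)$, $n \geq 2$. The error term is the volume of the ball raised to the power $d/(d+1)+\eps$, where $d = n(n+1)$ is the dimension of the symmetric space. This is the exact analogue of the bounds of Selberg and Lax--Phillips in rank one, and it requires no hypothesis on the non-tempered spectrum. The saving is $n+1$ times the one given by the spectral gap, and the result is new already for $Sp_4(\Z)$.
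\end{abstract}

\maketitle

\section{Introduction}

The non-Euclidean circle problem asks for the number of points of a lattice orbit in a large ball. For the hyperbolic plane, Selberg obtained the error term $V^{2/3}$, where $V$ is the volume of the ball \cite[Chapter 12]{Iw}. For real hyperbolic space of dimension $d$, Lax and Phillips \cite{LP} obtained $V^{d/(d+1)+\eps}$. In both cases there are finitely many secondary main terms coming from small eigenvalues.

In higher rank the asymptotic formula is known \cite{Ba, DRS, EM}, and so is a power saving \cite{DRS, GN, GNY}. These error terms are derived from the spectral gap and are far from $V^{d/(d+1)}$. The difficulty is that the non-tempered spectrum is now infinite, and cannot be absorbed into the main term. For $SL_n(\Z)$, Blomer and Lutsko \cite{BL} obtained much stronger bounds by a spectral analysis that uses a density theorem for non-tempered representations. No such theorem is available for general lattices. In this paper we reach the exponent $d/(d+1)$ for every lattice in the symplectic group. \\

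Let $G = Sp_{2n}(\R)$ and $K = G \cap O(2n)$, and let $\HH = G/K$ be the Siegel upper half space. Throughout we write
\[
  d = \dim \HH = n(n+1), \qquad \delta = \frac{d}{d+1}.
\]
For $x = gK$ and $y = hK$ put $H(x, y) = |g^{-1}h|$, where $|\cdot|$ is the Frobenius norm. The invariant measure of the ball $\{y : H(x, y) \leq T\}$ is asymptotic to $c_n T^d$ for some $c_n > 0$. (Measures are normalized in Section 2.)

\begin{theorem}\label{main} Let $n \geq 2$, let $\Gamma \subset Sp_{2n}(\R)$ be a lattice, and let $z, w \in \HH$. Then
\[
  \#\{\gamma \in \Gamma : H(z, \gamma w) \leq T\} = \frac{c_n T^d}{\vol(\Gamma \backslash G)} + O\bigl(T^{d - \delta + \eps}\bigr)
\]
for $T \geq 1$ and any $\eps > 0$. The implied constant depends on $\Gamma, z, w, \eps$.
\end{theorem}

The lattice may be cocompact or not, and the base points are arbitrary. The best previous bound that we are aware of combines the method of \cite{GN, GNY} with Oh's estimate for matrix coefficients \cite{Oh}. It gives $n/(d+1)$ in place of $\delta$, a saving that tends to $0$ with the rank, whereas $\delta$ tends to $1$. For $n = 2, 3, 4$ the savings $2/7$, $3/13$, $4/21$ become $6/7$, $12/13$, $20/21$. Taking differences, we obtain an asymptotic formula in thin shells.

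\begin{cor} Let $n \geq 2$ and $1/(d+1) < \theta < 1$. Then the number of $\gamma \in Sp_{2n}(\Z)$ with $T < |\gamma| \leq T + T^{\theta}$ is asymptotic to $d\, c_n T^{d-1+\theta}/\vol(Sp_{2n}(\Z) \backslash G)$.
\end{cor}

We do not claim that $\delta$ is best possible. For $\Gamma = Sp_{2n}(\Z)$ and $z = w = iI$, the integrality of $|\gamma|^2$ shows that it cannot be replaced by a number larger than $2$. \\

One might try to prove Theorem \ref{main} with the pre-trace formula. This would require uniform bounds for a spherical transform at all unitary parameters, including those near the walls, and a count of the non-tempered spectrum with high frequency. We avoid both. We cut the geodesic from $z$ to $\gamma w$ at an intermediate point, so that the counting function becomes an integral over $\Gamma \backslash G$ of a bilinear expression in two Poincar\'e series. The Cauchy--Schwarz inequality separates the two series. Their $L^2$-norms are then estimated by positivity and unfolding, which leaves an elementary volume computation (Lemma \ref{pairs}).

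Several ingredients have well-known precedents. Bilinear decompositions of balls in a discrete group were used by Bourgain and Kontorovich \cite{BK}. The separation of variables is a non-linear form of the double large sieve of Bombieri and Iwaniec \cite{BI}. Controlling the non-tempered spectrum by counting lattice points goes back to Sarnak and Xue \cite{SX}. The only deep input is Oh's bound, which we need for low frequencies.

\section{The Siegel upper half space}

We write points of $\HH$ as $x = X + iY$ and $y = U + iV$, and put
\[
  g_x = \begin{pmatrix} Y^{1/2} & XY^{-1/2}\\ 0 & Y^{-1/2}\end{pmatrix}, \qquad \Pi(x) = g_x g_x^t = \begin{pmatrix} Y + XY^{-1}X & XY^{-1}\\ Y^{-1}X & Y^{-1}\end{pmatrix}.
\]
Then $g_x (iI) = x$ and $\Pi(gx) = g\Pi(x) g^t$. The invariant measure is $d\mu = (\det Y)^{-n-1} dX\, dY$. We give $K$ mass one, normalize $dg = d\mu\, dk$, and put $v = \vol(\Gamma \backslash G)$.

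Every pair $(x, y)$ is $G$-equivalent to $(iI, ia^2)$ for a unique diagonal matrix $a = a(x, y)$ with entries $a_1 \geq \ldots \geq a_n \geq 1$. We have
\begin{equation}\label{height}
  H(x, y)^2 = \tr\bigl(Y^{-1}(U - X)V^{-1}(U - X) + Y^{-1}V + V^{-1}Y\bigr)
\end{equation}
and
\begin{equation}\label{det}
  \prod_{j=1}^n (a_j + a_j^{-1}) = \frac{|\det(x - \bar{y})|}{(\det Y \det V)^{1/2}}.
\end{equation}
For $A_1, \ldots, A_n \geq 1$, polar coordinates show that the set of $y$ with $a_j(z, y) \asymp A_j$ for all $j$ has measure $O(\prod_j A_j^{2(n+1-j)})$. Since $\Gamma$ is discrete, it follows that
\begin{equation}\label{crude}
  \#\{\gamma \in \Gamma : a_j(z, \gamma w) \asymp A_j \text{ for all } j\} \ll \prod_{j=1}^n A_j^{2(n+1-j)}.
\end{equation}

Given a scale $L \geq 2$, we use the coordinates $U$ and $q = (LV)^{-1}$, in which $d\mu = L^{d/2} dU\, dq$. We fix a sufficiently large constant $c$ and define
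\[
  \YY_L = \{y \in \HH : |U|, |V|, |q| \leq c\}, \qquad Q_L(y) = Q(U, q) = \begin{pmatrix} UqU & Uq\\ qU & q\end{pmatrix}.
\]
Thus $\Pi(y) = L Q_L(y) + O(1)$ on $\YY_L$.

The Lie algebra of $G$ acts on the triple $(U, V, q)$ by vector fields with polynomial coefficients independent of $L$. This is clear for translations and for $GL_n(\R)$. For symmetric $B$, the remaining fields $\dot{y} = -yBy$ are given by
\[
  \dot{U} = VBV - UBU, \qquad \dot{V} = -UBV - VBU, \qquad \dot{q} = qUB + BUq.
\]
The Laplacian $\Delta$ is induced by the Casimir element. Hence, if $\psi$ is a smooth function of $(U, V, q)$ whose derivatives of order $j$ are $O(t^j)$ for some $t \geq 1$, then
\begin{equation}\label{laplace}
  \Delta^j \psi \ll t^{2j} \quad \text{on } \YY_L.
\end{equation}

Our first lemma provides the intermediate point. We fix non-negative, non-zero smooth functions $\alpha_0(X, p)$ and $\beta_0(U)$ of symmetric matrices, supported in $|X|, |p - I|, |U - I| \leq 1/10$. We also fix a smooth compactly supported function $0 \leq \theta(V) \leq 1$ that equals $1$ near $0$. For large $S$ put
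\[
  \alpha(x) = \alpha_0(X, (SY)^{-1}), \qquad \beta(y) = \beta_0(U)\theta(V), \qquad W(x, y) = \int_G \alpha(gx)\beta(gy)\, dg.
\]

\begin{lemma}\label{unity} After multiplying $\alpha_0$ by a positive constant independent of $S$, we have
\[
  W(x, y) = 1 + O\bigl(S^{-2} + S a_n(x, y)^{-2}\bigr).
\]
\end{lemma}

\textbf{Proof.} By invariance we may take $x = iI/S$ and $y = ia^2/S$. Write $g = g_{x'} k g_x^{-1}$ with $x' = gx = X' + iY'$ and $k = \left(\begin{smallmatrix} k_1 & k_2\\ -k_2 & k_1\end{smallmatrix}\right) \in K$. Then
\[
  gy = X' + Y'^{1/2}\, k(ia^2)\, Y'^{1/2}.
\]
On the support of the integrand we have $\Re(gy) - X' \geq \frac{1}{2}I$, so the inverse of $gy - X'$ is bounded. Therefore
\begin{equation}\label{far}
  |(k(ia^2))^{-1}| \ll 1/S.
\end{equation}
The Cayley transform $\zeta$ of a point satisfying this bound is $I + O(1/S)$, and $K \cong U(n)$ acts by $\zeta \mapsto \kappa \zeta \kappa^t$. If $\kappa$ and $\kappa'$ both satisfy \eqref{far}, it follows that $\Im(\kappa' \kappa^{-1}) \ll 1/S$. So $k$ is confined to a set of measure $O(S^{-d/2})$. As $\int \alpha\, d\mu \ll S^{d/2}$, we obtain $W \ll 1$.

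We may therefore assume that $V_0 = Sa^{-2}$ is small. Then the identity satisfies \eqref{far}, so $k_2 \ll 1/S$. This confines $g = \left(\begin{smallmatrix} A & B\\ C & D\end{smallmatrix}\right)$ to a fixed compact set. We have
\[
  (S\, \Im(gx))^{-1} = DD^t + S^{-2}CC^t, \qquad gy = (A - iBV_0)(C - iDV_0)^{-1}.
\]
The first matrix is close to $I$, so $D^{-1}$ is bounded. The second is bounded and $g\binom{I}{-iV_0}$ has least singular value $\gg 1$, so $C^{-1}$ is bounded. Consequently $\Re(gx) = BD^{-1} + O(S^{-2})$ and $gy = AC^{-1} + O(|V_0|)$, and the integrand equals
\[
  \alpha_0(BD^{-1}, DD^t)\, \beta_0(AC^{-1}) + O(S^{-2} + |V_0|).
\]
Since $AC^{-1} - BD^{-1} = C^{-t}D^{-1}$, the main term is a compactly supported function on $G$. On its support $C^{-1}$ and $D^{-1}$ are bounded, so the approximation holds there too. Its integral is positive and independent of $S$. \qed\\

For $\xi = (X, p) \in \R^d$ and a symmetric $2n \times 2n$ matrix $Q$ we put
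\[
  u(\xi, Q) = \tr\left(\begin{pmatrix} p & -pX\\ -Xp & XpX\end{pmatrix} Q\right).
\]
This is linear in $Q$, and $u(\xi, Q(U, q)) = \tr(p(U - X)q(U - X))$. The next lemma shows that this phase is non-degenerate, uniformly as $q$ becomes singular.

\begin{lemma}\label{gradient} Let $|X|, |p - I| \leq 1/5$ and $|U - I|, |U' - I| \leq 1/10$. Let each of $q, q'$ be positive or negative semi-definite, and put $Q = Q(U, q)$, $Q' = Q(U', q')$. Then
\[
  |\nabla_{\xi}\, u(\xi, Q - Q')| \gg |Q - Q'|.
\]
\end{lemma}

\textbf{Proof.} Let $\varrho$ denote the left hand side. Put $M = (U - X)^{-1}$ and $s = (U - X)q(U - X)$, define $M', s'$ in the same way, and let $N = M - M'$. The derivatives with respect to $p$ and $X$ give
\[
  s - s' \ll \varrho, \qquad (Msp + psM) - (M's'p + ps'M') \ll \varrho,
\]
and hence $Nsp + psN \ll \varrho$. With $\tilde{N} = p^{-1/2}Np^{-1/2}$ and $\tilde{s} = p^{1/2}sp^{1/2}$ this becomes $\tilde{N}\tilde{s} + \tilde{s}\tilde{N} \ll \varrho$. In an eigenbasis of $\tilde{s}$ the entries of the last matrix are $\tilde{N}_{ij}(\tilde{s}_i + \tilde{s}_j)$, and all $\tilde{s}_i$ have the same sign. Thus $\tilde{N}\tilde{s} \ll \varrho$, and so $Ns \ll \varrho$. It follows that $s - s'$, $sM - s'M'$ and $MsM - M's'M'$ are all $O(\varrho)$. These are the blocks of $Q(U - X, q) - Q(U' - X, q')$, which has the same order of magnitude as $Q - Q'$. \qed

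\section{Mean values of Poincar\'e series}

For a bounded, compactly supported function $\psi$ on $\HH$ we put
\[
  E_w(g, \psi) = \sum_{\gamma \in \Gamma} \psi(g^{-1}\gamma w), \qquad E^0_w(g, \psi) = E_w(g, \psi) - \frac{1}{v}\int_{\HH} \psi\, d\mu.
\]
The second function is the projection of the first onto the orthogonal complement of the constants in $L^2(\Gamma \backslash G)$.

Let $t \geq 1$. By a \em system of cells \em in $\YY_L$ we mean a finite family of measurable sets $\ZZ \subset \YY_L$ with bounded overlap, such that $Q_L$ varies by $O(1/t)$ on each of them. We give two bounds for the associated Poincar\'e series. The first is purely geometric.

\begin{lemma}\label{pairs} For any system of cells in $\YY_L$ we have
\[
  \sum_{\ZZ} \int_{\Gamma \backslash G} E_w(g, \mathbf{1}_{\ZZ})^2\, dg \ll L^{\eps}\bigl(L^{d/2} + L^d t^{-d/2-n}\bigr).
\]
\end{lemma}

\textbf{Proof.} A system of cells for $t$ is also one for any smaller parameter, so we may assume $t \leq L$. By unfolding, the left hand side is $\ll \sum_{\gamma} \mathcal{V}(w, \gamma w)$, where
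\[
  \mathcal{V}(w, w') = \vol\{g \in G : gw, gw' \in \YY_L, \ Q_L(gw) - Q_L(gw') \ll 1/t\}.
\]
The finite stabilizer of $w$ contributes $O(\mu(\YY_L)) = O(L^{d/2})$. For all other $\gamma$ we have $a_1(w, \gamma w) - 1 \gg 1$. Under this condition we claim that $\mathcal{V}(w, w') = 0$ unless $a_1 \ll L/t$, and that
\begin{equation}\label{claim}
  \mathcal{V}(w, w') \ll L^{d/2 + \eps}\, t^{-n} \prod_{j=1}^n a_j^{-(n+1-j)}.
\end{equation}
By \eqref{crude}, the sum of the last product over all $\gamma$ with $a_1 \ll L/t$ is $O((L/t)^{d/2})$. So the claim implies the lemma.

Put $\kappa = a + a^{-1}$ and $\lambda = a - a^{-1}$. The pair $(w, w')$ is equivalent to $(ia^{-1}, ia)$. After a further rotation we may assume that
\[
  \Pi(w) = \frac{1}{2}\begin{pmatrix} \kappa & -\lambda\\ -\lambda & \kappa\end{pmatrix}, \qquad \Pi(w') = \frac{1}{2}\begin{pmatrix} \kappa & \lambda\\ \lambda & \kappa\end{pmatrix}.
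\]
Every $g$ counted by $\mathcal{V}$ satisfies
\begin{equation}\label{cond}
  g(\Pi(w') + \Pi(w))g^t \ll L, \qquad g(\Pi(w') - \Pi(w))g^t \ll L/t.
\end{equation}
Let $J$ be the standard symplectic matrix. Then $J$ times the second matrix in \eqref{cond} is conjugate to $J(\Pi(w') - \Pi(w))$, which has eigenvalues $\pm \lambda_j$. This proves $a_1 \ll L/t$.

We use the coordinates
\[
  g = \begin{pmatrix} I & X\\ 0 & I\end{pmatrix}\begin{pmatrix} D^{-t} & 0\\ 0 & D\end{pmatrix}\begin{pmatrix} I & 0\\ \Sigma & I\end{pmatrix},
\]
with $X, \Sigma$ symmetric. In these, $dg$ is a constant multiple of $|\det D|\, dX\, dD\, d\Sigma$. Since $\Re(gw)$ is bounded, the $X$-integral is $O(1)$. With $C = D\Sigma$, the lower right blocks in \eqref{cond} give
\[
  C\kappa C^t + D\kappa D^t \ll L, \qquad D(\Sigma\lambda + \lambda\Sigma)D^t \ll L/t.
\]
In particular the $j$-th columns of $C$ and $D$ are $O(\ell_j)$, where $\ell_j = (L/\kappa_j)^{1/2}$. We substitute
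\[
  D = b \cdot \diag(\ell_1, \ldots, \ell_n), \qquad \Sigma_{ij} = \frac{\ell_i}{\ell_j}s_{ij} \quad (i \leq j).
\]
Then
\[
  |\det D|\, dD\, d\Sigma = L^{d/2}\prod_{j=1}^n \kappa_j^{-(n+1-j)} \cdot |\det b|\, db\, ds.
\]
The columns $b_1, \ldots, b_n$ of $b$ are bounded, and the remaining conditions read
\begin{equation}\label{columns}
  \sum_{i \geq j} s_{ji}b_i + \sum_{i < j} \frac{\ell_i^2}{\ell_j^2}s_{ij}b_i \ll 1 \qquad (1 \leq j \leq n),
\end{equation}
\begin{equation}\label{fine}
  b\,\Omega\, b^t \ll \frac{1}{t}, \qquad \text{where } \Omega_{ij} = \Omega_{ji} = \frac{\lambda_i + \lambda_j}{\kappa_i}s_{ij} \quad (i \leq j).
\end{equation}

We first discard the region $|\det b| < L^{-M}$ for a large constant $M$. Here $|g| \ll L$. Writing $g = g_x k$ we have $D = Y^{-1/2}k_1$, so that $|\det k_1| \ll L^{O(1) - M}$. The function $\det k_1$ is real-analytic and non-zero on the compact connected group $K$. Hence this region has Haar measure $O(L^{-d})$ if $M$ is large enough, which is admissible for \eqref{claim}.

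Now fix $b$, and let $r_j$ for $j \geq 2$ be the distance from $b_j$ to the span of $b_1, b_{j+1}, \ldots, b_n$. Thus $|\det b| = |b_1| r_2 \cdots r_n$. The variables $s_{11}, \ldots, s_{1n}$ enter \eqref{fine} through $b_1 e^t + e b_1^t$, where $e = \sum_j c_j s_{1j}b_j$. Here $c_j \asymp 1$, because $\lambda_1 \asymp \kappa_1$. Since $|b_1e^t + eb_1^t| \geq |b_1||e|$, these variables lie in a set of measure
\[
  \ll (t|b_1|)^{-n}|\det b|^{-1},
\]
whatever the other $s_{ij}$ may be.

For $j \geq 2$ we project \eqref{columns} onto the orthogonal complement of $b_1$. This removes $s_{1j}$. Given the rows $2, \ldots, j-1$ of $s$, the row $(s_{jj}, \ldots, s_{jn})$ is then confined to a set of measure $O((r_j \cdots r_n)^{-1})$. Altogether,
\[
  \int\!\!\int |\det b|\, ds\, db \ll t^{-n}\int |b_1|^{-n}\prod_{j=2}^n r_j^{-(j-1)}\, db,
\]
where $L^{-M} \ll |b_1|, r_2, \ldots, r_n \ll 1$. As $r_j$ is the distance to a subspace of codimension $j-1$, integrating successively over $b_2, \ldots, b_n, b_1$ gives $O(t^{-n}(\log L)^n)$. This proves \eqref{claim}. \qed\\

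The second bound uses the spectral gap. Let $n \geq 2$, let $\pi$ be a unitary representation of $Sp_{2n}(\R)$ without non-zero invariant vectors, and let $\Phi$ be a $K$-invariant vector. Then \cite[Theorem 1.1]{Oh}, applied to the strongly orthogonal system of positive long roots, gives
\begin{equation}\label{oh}
  |\langle \pi(g_x)\Phi, \pi(g_y)\Phi\rangle| \ll_{\eps} \|\Phi\|^2 \prod_{j=1}^n a_j(x, y)^{-1+\eps}.
\end{equation}
For a cell $\ZZ$ we define
\[
  \sigma(\ZZ) = \sup_{\psi} \int_{\Gamma \backslash G} |E^0_w(g, \psi)|^2\, dg,
\]
where $\psi$ runs over the smooth functions supported in $\ZZ$ with $|\Delta^j\psi| \leq t^{2j}$ for $0 \leq j \leq d$. Clearly $\sum_{\ZZ}\sigma(\ZZ)$ satisfies the bound of Lemma \ref{pairs}.

\begin{lemma}\label{gap} For any system of cells in $\YY_L$ we have
\[
  \sum_{\ZZ} \sigma(\ZZ) \ll L^{d - n + \eps}\, t^n.
\]
\end{lemma}

\textbf{Proof.} Let $\mathcal{B}$ be the ball of radius $1/t$ about $w$. After rescaling, Sobolev's inequality and interior elliptic estimates show that
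\[
  |F(w)|^2 \ll t^d \sum_{j=0}^d \int_{\mathcal{B}} |t^{-2j}\Delta^j F|^2\, d\mu
\]
for smooth $F$. By the Hahn--Banach theorem there are $\phi_j \in L^2(\mathcal{B})$ with $\|\phi_j\|^2 \ll t^d$ such that $F(w) = \sum_j \int \phi_j\, t^{-2j}\Delta^jF\, d\mu$ for all such $F$. Applying this to $w' \mapsto E_{w'}(g, \psi)$, we get
\[
  E^0_w(g, \psi) = \sum_{j=0}^d \int_{\HH} t^{-2j}\Delta^j\psi(y)\, \Phi_j(gy)\, d\mu(y),
\]
where $\Phi_j$ is $\sum_{\gamma}\phi_j(\gamma\, \cdot)$ minus its mean value. This is a $K$-invariant element of $L^2(\Gamma \backslash G)$, orthogonal to the constants, with $\|\Phi_j\|^2 \ll t^d$. Now \eqref{oh} gives
\begin{equation}\label{double}
  \sum_{\ZZ}\sigma(\ZZ) \ll t^d \int\!\!\int \prod_{j=1}^n a_j(y, y')^{-1+\eps}\, d\mu(y)\, d\mu(y'),
\end{equation}
where the integral is over $y, y' \in \YY_L$ with $Q_L(y) - Q_L(y') \ll 1/t$. In particular $q - q' \ll 1/t$ and $q(U - U') \ll 1/t$.

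By symmetry we may assume $\det q \leq \det q'$. Put $B = U - U'$. Since $|\det(y - \bar{y}')| \geq |\det B|$, formula \eqref{det} yields
\[
  \prod_{j=1}^n a_j^{-1} \ll \bigl(L^n \det q\, |\det B|\bigr)^{-1}.
\]
We work in an eigenbasis of $q$, with eigenvalues $q_1 \geq \ldots \geq q_n$. The integral of $|\det B|^{-1+\eps}$ over the bounded diagonal entries of $B$ is $O(1)$. This follows by $n$ applications of the bound $\int_{|x| \ll 1} |Ax + A'|^{-1+\eps}dx \ll |A|^{-1+\eps}$. For $i < j$ the entry $B_{ij}$ is $O(1/(tq_i))$. The variable $q'$ contributes $O(t^{-d/2})$, and $U$ contributes $O(1)$. So the right hand side of \eqref{double} is
\[
  \ll t^d L^{d - n + n\eps}\, t^{-d/2}\int_{0 < q_n < \ldots < q_1 \ll 1}\ \prod_{i<j}\frac{q_i - q_j}{tq_i}\prod_{j=1}^n \frac{dq_j}{q_j^{1-\eps}} \ll L^{d - n + n\eps}\, t^n. \qed
\]

\section{Proof of Theorem \ref{main}}

Let $T$ be large, and put
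\[
  S = T^{\frac{n}{n+1}}, \qquad R = T^2/S = T^{\frac{n+2}{n+1}}, \qquad \eta = T^{-\delta}.
\]
For $x \in \supp\alpha \subset \YY_S$ we write $\xi(x) = (X, p)$ with $p = (SY)^{-1}$. For $y \in \supp\beta$ we write $q = (RV)^{-1}$ and $Q = Q(U, q)$. Then $u = u(\xi(x), Q) \asymp |q|$, and \eqref{height} shows that
\begin{equation}\label{approx}
  T^{-2}H(x, y)^2 = u + O(R^{-1} + uS^{-2}) = u + O((1 + u)/T).
\end{equation}

\subsection{Unfolding} Choose even smooth functions $0 \leq f^{\pm} \leq 1$ whose $j$-th derivatives are $O(\eta^{-j})$, such that
\[
  \mathbf{1}_{|u| \leq 1 - 2\eta} \leq f^- \leq \mathbf{1}_{|u| \leq 1 - \eta}, \qquad \mathbf{1}_{|u| \leq 1 + \eta} \leq f^+ \leq \mathbf{1}_{|u| \leq 1 + 2\eta}.
\]
Let $\tilde{\beta}$ be the product of $\beta$ and a fixed smooth cut-off in $q$ that equals $1$ whenever $u \leq 2$. Then $\tilde{\beta}$ is supported in $\YY_R$. Put $k^{\pm}(x, y) = \alpha(x)\tilde{\beta}(y)f^{\pm}(u)$. By \eqref{approx},
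\begin{equation}\label{sandwich}
  \int_G k^-(gx, gy)\, dg \leq W(x, y)\, \mathbf{1}_{H(x, y) \leq T} \leq \int_G k^+(gx, gy)\, dg.
\end{equation}
By Lemma \ref{unity} and \eqref{crude},
\begin{equation}\label{Werror}
  \sum_{H(z, \gamma w) \leq T} |W(z, \gamma w) - 1| \ll T^dS^{-2} + T^{d-2}S\log T \ll T^{d-1}.
\end{equation}
On the other hand,
\begin{equation}\label{unfold}
\begin{split}
  \sum_{\gamma}\int_G k^{\pm}(gz, g\gamma w)\, dg & = \int_{\Gamma \backslash G}\sum_{\gamma_1, \gamma_2} k^{\pm}(g^{-1}\gamma_1z, g^{-1}\gamma_2w)\, dg\\
  & = \frac{1}{v}\int\!\!\int k^{\pm}\, d\mu\, d\mu + \EE(f^{\pm}),
\end{split}
\end{equation}
where
\[
  \EE(f) = \int_{\Gamma \backslash G}\sum_{\gamma}\alpha(g^{-1}\gamma z)\, \Psi_g\bigl(\xi(g^{-1}\gamma z)\bigr)\, dg, \qquad \Psi_g(\xi) = E^0_w\bigl(g, \tilde{\beta} \cdot f(u(\xi, Q_R))\bigr).
\]

We have $d\mu\, d\mu = T^d\, d\xi\, dU\, dq$. The function $u$ is linear in $q$, and $\theta(V) = 1$ outside a set of $q$ of measure $O(1/R)$. Hence
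\[
  \int\!\!\int k^{\pm}\, d\mu\, d\mu = c'T^d(1 + O(\eta))
\]
with $c'$ independent of $T$. Integrating \eqref{sandwich} over $y$, and using the analogue of \eqref{Werror} for $\mu$, we see that $c' = c_n$. In view of \eqref{sandwich}--\eqref{unfold}, it remains to prove that
\begin{equation}\label{goal}
  \EE(f^{\pm}) \ll T^{d - \delta + \eps}.
\end{equation}

We make a smooth dyadic decomposition $f^{\pm} = \sum_t f_t$ over $t = 1, 2, 4, \ldots$, where the Fourier transform $\hat{f}_t(\tau)$ is supported on $|\tau| \asymp t$ (on $|\tau| \ll 1$ if $t = 1$). The derivative of $f^{\pm}$ has bounded $L^1$-norm and is supported within $2\eta$ of $\pm 1$. Therefore $\|\hat{f}_t\|_1 \ll 1$, and for all $j, M \geq 0$ and $u \geq 0$ we have
\begin{equation}\label{ft}
  t^{-j}f_t^{(j)}(u) \ll (1 + \eta t)^{-M}(1 + t|u - 1|)^{-M}.
\end{equation}
By Lemma \ref{pairs} with $t = 1$, the functions $E_z(g, \mathbf{1}_{\YY_S})$ and $E_w(g, \mathbf{1}_{\YY_R})$ have $L^2$-norm $T^{O(1)}$. So the terms with $t > T^{\delta + \eps}$ are negligible. We assume $t \leq T^{\delta + \eps}$ from now on, and define $\Psi_g$ with $f = f_t$.

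\subsection{Separating the two series} Fix a smooth function $\chi(\xi) \geq 0$, supported in $|X|, |p - I| \leq 1/5$ and equal to $1$ near $\supp\alpha_0$. Cover $\supp\alpha_0$ by a grid of cubes of side $\asymp 1/t$ on which $\chi = 1$. Their preimages in $\supp\alpha$ form a system of cells in $\YY_S$. On each cube $\mathcal{C}$, Sobolev's inequality gives
\[
  \sup_{\mathcal{C}}|\Psi_g|^2 \ll t^d\sum_{|m| \leq d}\int_{\mathcal{C}}|(t^{-1}\partial_{\xi})^m\Psi_g|^2\, d\xi.
\]
Hence, by the Cauchy--Schwarz inequality and Lemma \ref{pairs},
\begin{equation}\label{cs}
  |\EE(f_t)|^2 \ll T^{\eps}\bigl(S^{d/2} + S^dt^{-d/2-n}\bigr)\, t^d\sum_{|m| \leq d}\int_{\Gamma \backslash G}\int \chi\, |(t^{-1}\partial_{\xi})^m\Psi_g|^2\, d\xi\, dg.
\end{equation}

Fix the multi-index $m$, and put $F(\xi, Q) = (t^{-1}\partial_{\xi})^m f_t(u(\xi, Q))$. This is a combination of the functions $t^{-j}f_t^{(j)}(u)$, with coefficients that are polynomials in $(\xi, Q)$ of bounded size. We claim that for $Q, Q' \in Q_R(\supp\tilde{\beta})$ and any $M$,
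\begin{equation}\label{orth}
  \int \chi(\xi)F(\xi, Q)\overline{F(\xi, Q')}\, d\xi \ll T^{-M} \qquad \text{if } |Q - Q'| \geq T^{2\eps}/t.
\end{equation}
The hypothesis implies that $t$ is large. By \eqref{ft}, the integral is negligible unless some $\xi_0 \in \supp\chi$ satisfies
\[
  u(\xi_0, Q) = 1 + O(T^{\eps}/t), \qquad u(\xi_0, Q') = 1 + O(T^{\eps}/t).
\]
Alternatively, Fourier inversion expresses it in terms of oscillatory integrals with phase $u(\xi, \tau Q - \tau'Q')$, where $|\tau| \asymp |\tau'| \asymp t$. All derivatives of this phase are $O(|\tau Q - \tau'Q'|)$, and by Lemma \ref{gradient} its gradient has exactly this order. Integrating by parts, we see that the integral is negligible unless $|\tau Q - \tau'Q'| \leq T^{\eps}$ for some such $\tau, \tau'$. If both conditions hold, then applying $u(\xi_0, \cdot)$ gives $\tau - \tau' \ll T^{\eps}$, and so $Q - Q' \ll T^{\eps}/t$. This proves \eqref{orth}.

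Let $1 = \sum_{\omega}\rho(tQ - \omega)$ be a smooth, compactly supported partition of unity, indexed by the integral symmetric $2n \times 2n$ matrices. The supports $\ZZ_{\omega}$ of the functions $\tilde{\beta} \cdot \rho(tQ_R - \omega)$ form a system of cells in $\YY_R$. For each non-empty cell pick $Q_{\omega} \in Q_R(\ZZ_{\omega})$. We have
\[
  (t^{-1}\partial_{\xi})^m\Psi_g(\xi) = \sum_{\omega}E^0_w(g, \psi_{\omega, \xi}), \qquad \psi_{\omega, \xi} = \tilde{\beta} \cdot \rho(tQ_R - \omega)F(\xi, Q_R).
\]
By \eqref{orth}, each term of this sum is orthogonal in $L^2(\chi\, d\xi)$ to all but $T^{O(\eps)}$ of the others, up to an error that remains negligible after integration over $g$. By \eqref{laplace} and \eqref{ft},
\[
  \Delta^j\psi_{\omega, \xi} \ll t^{2j}(1 + t|u(\xi, Q_{\omega}) - 1|)^{-1}.
\]
Since $u$ is linear in $p$, polar coordinates in $p$ give
\[
  \int\chi(\xi)(1 + t|u(\xi, Q_{\omega}) - 1|)^{-2}\, d\xi \ll 1/t.
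\]
After renaming $\eps$, we conclude that
\[
  \int_{\Gamma \backslash G}\int \chi\, |(t^{-1}\partial_{\xi})^m\Psi_g|^2\, d\xi\, dg \ll \frac{T^{\eps}}{t}\sum_{\omega}\sigma(\ZZ_{\omega}) + T^{-M}.
\]
We estimate the last sum by Lemma \ref{pairs} or by Lemma \ref{gap}, and insert the result into \eqref{cs}. Since $SR = T^2$, this gives
\begin{equation}\label{key}
  \frac{|\EE(f_t)|^2}{T^{2d + \eps}} \ll \frac{1}{t}\Bigl(\Bigl(\frac{t}{S}\Bigr)^{d/2} + t^{-n}\Bigr)\min\Bigl(\Bigl(\frac{t}{R}\Bigr)^{d/2} + t^{-n},\ \frac{t^{d/2 + n}}{R^n}\Bigr).
\end{equation}

\subsection{Conclusion} Put $t_0 = T^{2\delta/(2n+1)}$. If $t_0 \leq t \leq T^{\delta + \eps}$, we take the first term in the minimum. As $S \leq R$ and $S^{d/4} = T^{n^2/4}$, we obtain
\[
  \EE(f_t) \ll T^{d + \eps}\bigl(t^{(d-1)/2}T^{-d/2} + t^{(n+1)(n-2)/4}T^{-n^2/4} + t^{-n-1/2}\bigr).
\]
Each of the three terms in parentheses is at most $T^{-\delta + O(\eps)}$. For the first this is the identity $\delta(d+1) = d$. For the second it follows from $\delta(n^2 - n + 2) \leq n^2$. For the third it is the definition of $t_0$.

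If $t < t_0$, then $t \leq T^{2/(2n+1)} \leq T^{n/(n+3)}$, so that $(t/S)^{d/2} \leq t^{-n}$. The second term in the minimum now gives
\[
  \EE(f_t) \ll T^{d + \eps}\, t_0^{(d-2)/4}R^{-n/2}.
\]
This is $O(T^{d - \delta + \eps})$ provided that
\[
  \delta(n+1)(n+5) \leq (n+2)(2n+1).
\]
For $n = 2$ this reads $18 \leq 20$, and for $n \geq 3$ it holds even with $1$ in place of $\delta$. Summing over the $O(\log T)$ values of $t$ proves \eqref{goal}, and with it Theorem \ref{main}. \qed\\

\emph{Remark:} The exponent $\delta$ is determined by the diagonal terms $L^{d/2}$ in Lemma \ref{pairs}. The extra factor $t^{-n}$ in the off-diagonal term takes the place of a density theorem. The unequal choice of $S$ and $R$ is made so that the two ranges of $t$ also meet for $n = 2$ and $n = 3$.

\end{document}
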